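\documentclass{article}

\usepackage{amsthm, amssymb, amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\mf}{\mathfrak}
\newcommand{\mc}{\mathcal}

\title{Power Saving Asymptotics for Linear Equations in Primes from Specified Chebotarev Classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kane counted the solutions to a linear equation in primes with prescribed Artin symbols, saving a power of a logarithm. We save a power of the size of the primes, with constants polynomial in the discriminants and the coefficients. The exponent is explicit, and it is best possible when there are enough variables. For two primes we bound the exceptional set with a power saving. We also save a power for every system of linear forms of finite complexity. The proofs combine the recent zero-free half-plane for Dedekind zeta functions with polynomial bounds for the exponential sums and Gowers norms attached to norm forms.
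\end{abstract}

\section{Introduction and Statement of Results}

In 2010 Kane \cite{Kane} showed that the asymptotic formula in Vinogradov's three primes theorem survives when each prime is confined to a Chebotarev class. For $1\le i\le k$ let $K_i/\Q$ be a finite Galois extension with group $G_i$, and let $C_i$ be a conjugacy class of $G_i$. Put $\Lambda_{C_i}(p)=\log p$ if $p$ is an unramified prime with $[K_i/\Q,p]=C_i$, and let $\Lambda_{C_i}$ vanish at all other integers. Let $K_i^a$ be the largest abelian subfield of $K_i$, and let $D>0$ be the least common multiple of the discriminants of the $K_i^a$. The image of $C_i$ in $\Gal(K_i^a/\Q)$ corresponds to a coset $H_i\subset(\Z/D\Z)^*$.

Given non-zero integers $a_1,\ldots,a_k$ with greatest common divisor $1$, define $E(N)$ by
\begin{equation}\label{EDef}
\sum_{\substack{x_1,\ldots,x_k\le X\\ \sum a_ix_i=N}}\ \prod_{i=1}^k\Lambda_{C_i}(x_i)=\left(\prod_{i=1}^k\frac{|C_i|}{|G_i|}\right)C_\infty C_D\prod_{p\nmid D}C_p+E(N).
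\end{equation}
Here $C_\infty$ is the density at $N$ of the image of Lebesgue measure on $[0,X]^k$ under $\sum a_ix_i$. The factor $C_D$ is $D$ times the probability that $\sum a_ix_i\equiv N\pmod D$ for independent uniform $x_i\in H_i$. The factor $C_p$ is $p$ times the corresponding probability modulo $p$, for $x_i\in(\Z/p\Z)^*$. Thus the main term is what one predicts from the densities of the classes and from the congruences that their primes must satisfy.

\begin{thm}[Kane]\label{KaneThm}
Fix $K_i,C_i,a_i$ and $A>0$. If $k\ge3$, then $E(N)=O(X^{k-1}\log^{-A}X)$ for every $N$. If $k=2$, this bound holds with $O(X\log^{-A}X)$ exceptional $N$.
\end{thm}

Frei and Tinkov\'a \cite{FT} extended the asymptotic to all systems of finite complexity, using the work of Green, Tao and Ziegler \cite{GT,GTZ}. Their error term is qualitative, and they ask for an explicit one. For unrestricted primes, Leng \cite{Leng} saves any power of $\log X$ in such systems by means of the inverse theorem of Leng, Sah and Sawhney \cite{LSS}.

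Under the generalized Riemann hypothesis, Frei, Koymans and Sofos \cite{FKS} treat three primes that split in Kummer fields. For two unrestricted primes, a power saving for the exceptional set goes back to Montgomery and Vaughan \cite{MV}; see Pintz and Alth\"ofer \cite{PA} for a recent exponent. We know of no earlier unconditional power saving in Theorem \ref{KaneThm} for general Galois extensions.

Such a saving requires a zero-free half-plane (see Proposition \ref{OptimalProp}). Let $\eta\in[0,1/2]$ be the largest number such that no Dedekind zeta function vanishes in $\Re s>1-\eta$. A finite-order Hecke $L$-function is a factor of the zeta function of a class field, so it does not vanish there either. OpenAI \cite{QRH} found a zero-free half-plane for Dirichlet $L$-functions and for Hecke $L$-functions over $\Q(\sqrt{-3})$. Cureton and Thorner \cite{CT} extended the method to all fields, obtaining $\eta\ge1/32$. We quote the Main Theorem of Liu's preprint \cite{Liu}.

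\begin{thm}[Liu]\label{LiuThm}
No finite-order Hecke $L$-function of any number field vanishes in $\Re s>0.874887$. In particular, $\eta>1/8$.
\end{thm}

Our exponents depend on the fields only through the following quantity.

\begin{defn}
For a conjugacy class $C$ of a finite group $G$, let $d(C)$ be the least index of an abelian subgroup of $G$ that meets $C$.
\end{defn}

\begin{thm}\label{MainThm}
Let $k,d\ge2$, and suppose that $d(C_i)\le d$ for at least $\max(1,k-2)$ of the indices $i$. Let $\Delta\ge2$ bound the $|a_i|$ and the absolute discriminants of the $K_i$. Put
$$
\rho=\frac{2\eta}{d^2+d+2}>\frac1{4(d^2+d+2)}.
$$
Let $X\ge2$ and $\epsilon>0$. If $k\ge3$, then for every $N$
$$
E(N)\ll\Delta^{O(1)}X^{k-1-\min(\eta,\,(k-2)\rho)+\epsilon}.
$$
If $k=2$, then
$$
\sum_{N\ne0}|E(N)|^2\ll\Delta^{O(1)}X^{3-2\rho+\epsilon}.
$$
The implied constants depend only on $k,d$ and $\epsilon$.
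\end{thm}

\begin{thm}\label{SystemThm}
For all $k$ and $d$ there is a $c>0$ with the following property. Suppose that $d(C_i)\le d$ for all $i$. Let $\psi_1,\ldots,\psi_k:\Z^n\to\Z$ be affine forms whose linear parts are non-zero and pairwise non-proportional. Let $\Delta\ge2$ bound the coefficients of these linear parts and the discriminants of the $K_i$ in absolute value. Let $X\ge2$, and let $\Omega\subset[-X,X]^n$ be a convex set on which $0<\psi_i\le X$ for all $i$. Then
$$
\sum_{x\in\Omega\cap\Z^n}\prod_{i=1}^k\Lambda_{C_i}(\psi_i(x))=\left(\prod_{i=1}^k\frac{|C_i|}{|G_i|}\right)\mathrm{vol}(\Omega)\,C_D\prod_{p\nmid D}C_p+O(\Delta^{O(1)}X^{n-c}),
$$
where now
$$
C_D=\frac1{D^n}\sum_{x\bmod D}\prod_{i=1}^k\frac{D}{|H_i|}1_{H_i}(\psi_i(x)),\qquad
C_p=\frac1{p^n}\sum_{x\bmod p}\prod_{i=1}^k\frac p{p-1}1_{p\nmid\psi_i(x)}.
$$
The implied constants depend only on $k,n$ and $d$.
\end{thm}

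When $k\ge(d^2+d+6)/2$, the exponent in Theorem \ref{MainThm} is $k-1-\eta+\epsilon$. It is independent of the fields, and Proposition \ref{OptimalProp} shows that $\eta$ cannot be replaced by any larger number.

For $k=2$, take $a_1=a_2=1$ and fix the fields. If $X/2\le N\le X$ and no local factor vanishes, the main term of \eqref{EDef} is $\gg X$. Hence at most $O(X^{1-1/(2(d^2+d+2))})$ locally representable integers $N\le X$ fail to be the sum of a prime from $C_1$ and a prime from $C_2$. Only one of the two classes need have $d(C_i)\le d$.

One would like a saving independent of the fields for small $k$ as well. We have not obtained this. Our proof of Theorem \ref{MainThm} would give it, with $\rho=\eta-1/4$, if it were known that $\eta>1/4$.

\section{Overview}

\subsection{The Proof of Theorem \ref{KaneThm}}

Kane expresses the generating function of a class through Hecke characters of a subfield $L$. Near rationals of small denominator he uses the classical zero-free region. Elsewhere he must bound sums of $e(\alpha\Nm\mf b)$ over ideals. He covers a lattice in $L$ by parallel line segments, on which the norm is a polynomial, and applies Weyl differencing. The saving that results is exponentially small in $[L:\Q]$.

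For systems, \cite{FT} replaces $e(\alpha n)$ by nilsequences, as Browning and Matthiesen \cite{BM} had done for norm forms. The known inverse theorems lose more than a polynomial, so that route does not give a power saving even with Theorem \ref{LiuThm}.

\subsection{Outline of Our Proof}

We keep Kane's line segments, but average over their directions. Along the direction $b$, the norm has leading coefficient $\Nm b$, and these coefficients are dense among the integers up to a factor $X^\epsilon$. In Section \ref{PrelimSec} we use this to bound $\sum\Lambda_C(n)F(n)$, for any bounded $F$, by averages over $m$ of short sums of $F(mt^r+\cdots)$.

In Section \ref{SSec} we take $F(n)=e(\alpha n)$ and apply Vinogradov's mean value theorem. The zeros of $L$-functions enter our upper bounds only through Proposition \ref{MajorProp}.

Section \ref{GowersSec} contains the main new argument, a substitute for Weyl's inequality when $F$ is dual to a Gowers norm. We first remove the lower order terms of the polynomials. We then reach a frequency function $\Phi(t)$ which behaves like a polynomial of degree at most $h$, while $t^d\Phi(t)$ behaves like one of degree less than $h+d$. The invertibility of an inclusion matrix forces the degree of $\Phi$ to drop. Induction bounds the $U^{s+1}$ norm by a power of the $U^s$ norm. The general strategy of lowering degrees is Peluse's \cite{Peluse}, and the replacement of a function by a dual function is the device called stashing by Manners \cite{Manners}.

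Sections \ref{MainSec} and \ref{SystemSec} deduce the two theorems. Section \ref{AppSec} applies them to bounds of Linnik type.

\section{Preliminaries}\label{PrelimSec}

\subsection{Asymptotic Notation}

We write $e(x)=e^{2\pi ix}$, $\|x\|$ for the distance to $\Z$, and $\E$ for an average. A function is \emph{bounded} if its absolute value is at most $1$. The notation $U\lesssim V$ means $|U|\ll_\epsilon\Delta^{O(1)}X^\epsilon V$ for every $\epsilon>0$. Constants may depend on $k,n,d$ and the order of any Gowers norm in use. Both theorems are trivial when $X\le\Delta^{O(1)}$, so we assume that $X$ exceeds a large fixed power of $\Delta$.

\subsection{Class Field Theory}

Until Section \ref{MainSec} we fix one of the classes, drop the index $i$, and suppose that $d\ge\max(2,d(C))$. Minkowski's bound gives $|G|\ll\log\Delta$.

Choose an abelian subgroup $G'$ of index $r=d(C)$ and an element $c\in C\cap G'$. Let $L$ be the fixed field of $G'$. A character $\xi$ of $G'$ is a finite-order Hecke character of $L$, and its conductor $\mf f$ satisfies $|d_L|\Nm\mf f\le\Delta$ by the conductor-discriminant formula. Write $-L'/L(s,\xi)=\sum\Lambda_\xi(n)n^{-s}$.

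The formula for an induced character gives $\sum_\xi\bar\xi(c)\,\mathrm{Ind}_{G'}^G\xi=(|G|/|C|)1_C$. At an unramified prime, $\Lambda_\xi(p)$ is $\log p$ times the value of $\mathrm{Ind}_{G'}^G\xi$ at $[K/\Q,p]$. Hence, as in \cite{Kane},
\begin{equation}\label{Deuring}
\sum_{n\le X}\Big|\Lambda_C(n)-\frac{|C|}{|G|}\sum_\xi\bar\xi(c)\Lambda_\xi(n)\Big|\lesssim X^{1/2}.
\end{equation}

\subsection{Local Approximations}

\begin{defn}
Let $\nu=\frac{|C|}{|G|}\frac D{|H|}1_H$, a function modulo $D$. Let $\mf g(a/q)$ be $|C|/|G|$ times the mean of $e(ab/q)$ over those $b\in(\Z/qD\Z)^*$ that lie over $H$.
\end{defn}

By the Chinese Remainder Theorem, $\mf g(x)=0$ unless $x=a/D+a'/q'$ with $(q',a'D)=1$. In that case
\begin{equation}\label{gFormula}
\mf g(x)=\frac{\mu(q')}{\phi(q')}\,\E_{n\bmod D}\,\nu(n)e(an/D).
\end{equation}
In particular $|\mf g|\le1$, and $\mf g(a/q)\ll Dq^{\epsilon-1}$ when $(a,q)=1$.

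We use a variant of Heath-Brown's approximation \cite{HB2} to the von Mangoldt function.

\begin{defn}
Let $Q=X^{\eta/(10k)}$, and let $c_q$ be Ramanujan's sum. Put
\begin{equation}\label{SharpDef}
\Lambda^\sharp(n)=\nu(n)\sum_{\substack{q\le Q\\(q,D)=1}}\frac{\mu(q)}{\phi(q)}c_q(n)=\sum_x\mf g(x)e(-xn),
\end{equation}
where $x\in\Q/\Z$ runs over the points in \eqref{gFormula} with $q'\le Q$. Let $\Lambda^\flat=(\Lambda_C-\Lambda^\sharp)1_{[1,X]}$.
\end{defn}

Since $c_q(n)=\sum_{\ell|(q,n)}\ell\mu(q/\ell)$, we also have
\begin{equation}\label{SharpTypeI}
\Lambda^\sharp(n)=\nu(n)\sum_{\ell|n,\ \ell\le Q}b_\ell\qquad\textrm{with }b_\ell\lesssim1.
\end{equation}
In particular $\Lambda^\flat\lesssim1$.

\subsection{Reduction to Polynomial Sums}

\begin{lem}\label{HBLem}
Fix an integer $J\ge3$ and let $U=X^{1/J}$. If $F$ is bounded, then $\sum_{n\le X}\Lambda_C(n)F(n)\lesssim X^{1/2}+\Sigma$, where $\Sigma$ is a sum of one of the forms
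\begin{align*}
\textrm{(I)}\quad&\sum_{\ell\le X/U^2}\Big|\sum_{\Nm\mf b\in I_\ell}\xi(\mf b)F(\ell\Nm\mf b)\Big|,&&I_\ell\subset[1,X/\ell]\textrm{ intervals},\\
\textrm{(II)}\quad&\Big|\sum_{\substack{t\le T,\ m\le M\\ mt\le X}}\lambda(t)\lambda'(m)F(mt)\Big|,&&U\le T\ll U^2,\quad M\ll X/T,
\end{align*}
with $\lambda,\lambda'$ bounded.
\end{lem}
\begin{proof}
By \eqref{Deuring} we may replace $\Lambda_C$ by some $\Lambda_\xi$. Let $\mc L=L(s,\xi)$, and let $\mc M$ be the Dirichlet series of $1/\mc L$ truncated at $U$. We use Heath-Brown's identity \cite{HB1}: since $(1-\mc{ML})^J$ has no terms with $n\le X$, the series $-\mc L'/\mc L$ agrees up to $X$ with
$$
\sum_{j=1}^J(-1)^j\binom Jj\mc M^j\mc L^{j-1}\mc L'.
$$
All coefficients here are $\lesssim1$. Split each variable into dyadic ranges $[N_i,2N_i)$. If some $N_i>U^2$, that variable belongs to $\mc L$ or $\mc L'$, and partial summation gives (I). If some subproduct of the $N_i$ lies in $[U,U^2]$, we get (II). Otherwise $\prod N_i<U$, and the contribution is $\lesssim U$.
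\end{proof}

\begin{defn}
For bounded functions $F,\lambda$ on $\Z$ and integers $r,T\ge1$, let
$$
W_{r,T,\lambda}(F;m)=\sup_{P,\gamma}\Big|\frac1T\sum_{t=1}^T\lambda(t)e(\gamma t)F(P(t))\Big|.
$$
The supremum is over $\gamma\in\R$ and over $P\in\Z[t]$ with $\deg(P(t)-mt^r)<r$.
\end{defn}

\begin{lem}\label{LinesLem}
Let $L$ have degree $r\le d$, and let $\xi$ be a narrow ray class character modulo $\mf f$, with $|d_L|\Nm\mf f\le\Delta^{O(1)}$. Let $AT^r\le X$. Then for bounded $F$ and intervals $I_\ell\subset[1,X/\ell]$,
$$
\sum_{\ell\le A}\Big|\sum_{\Nm\mf b\in I_\ell}\xi(\mf b)F(\ell\Nm\mf b)\Big|\lesssim AT^r+T^r\sum_{|m|\le X/T^r}W_{r,T,1}(F;m).
$$
\end{lem}
\begin{proof}
Write the ideals of one class as $\mf b=x\mf c^{-1}$, where $\mf c$ is a fixed integral ideal prime to $\mf f$ and $0\ne x\in\mf c$. We first remove the units. Let $\mc H$ be the group of tuples $y=(y_v)_{v|\infty}$ of positive reals with $\prod y_v^{[L_v:\R]}=1$. With $|\cdot|_v$ the ordinary absolute value, put
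$$
\mc R_y=\{x\ne0:\ |x|_v\le2y_v|\Nm x|^{1/r}\textrm{ for all }v\}.
$$
The Haar measure of $\{y:x\in\mc R_y\}$ is a positive constant depending only on the signature of $L$. So the sum over the class is $O(1)$ times the integral, over $y$ in $\mc H$ modulo units, of the sum over $x\in\mf c\cap\mc R_y$. The class number times the regulator is $\ll|d_L|^{O(1)}$. It therefore suffices to treat one pair $(\mf c,y)$.

Let $\mc B(Z)=\{x:|x|_v\le y_v(Z\Nm\mf c)^{1/r}\textrm{ for all }v\}$. Fix $\ell$ and put $Z=X/\ell$. The $x$ in our sum lie in $2\mc B(Z)$. Non-zero elements of $\mf c$ have absolute norm at least $\Nm\mf c$, so packing gives $|\mf c\cap3\mc B(Z)|\ll Z$. Our set of directions is
$$
\mc V_\ell=\mf{fc}\cap\mc B(Z/T^r).
$$
By Blichfeldt's theorem, $|\mc V_\ell|\gg\Delta^{-O(1)}Z/T^r$.

Fix $b\in\mc V_\ell$, replace $x$ by $x+tb$, and average over $1\le t\le T$. Now $x$ ranges over $\mf c\cap3\mc B(Z)$. The conditions on $x+tb$ are $O(1)$ polynomial inequalities in $t$ of bounded degree, and so are conditions fixing its signs at the real places. They cut $[1,T]$ into $O(1)$ intervals. On each of these $\xi((x+tb)\mf c^{-1})$ is constant, because $b\in\mf f$. The argument of $F$ is $\pm\ell\Nm(x+tb)/\Nm\mf c$, which lies in $\Z[t]$ because $x,b\in\mf c$. Completing the sums over $t$, we bound the inner sum of the lemma by
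$$
\lesssim Z\sum_\pm W_{r,T,1}(F;\pm m),\qquad m=\ell|\Nm b|/\Nm\mf c\le X/T^r.
$$

Average this over $b\in\mc V_\ell$ and sum over $\ell$. Each pair $(\ell,b)$ receives weight $\lesssim T^r$. At most $A$ pairs have $m=0$. A value $m\ne0$ determines $\ell$ and the ideal $b\mf c^{-1}$ up to $O(X^\epsilon)$ choices. Two generators of one ideal in $\mc V_\ell$ differ by a unit $u$ with $\log|u|_v=O(\log X)$ for all $v$. There are $O(\log^rX)$ such units, uniformly in $L$, since there are finitely many algebraic integers of bounded degree and height. So each $m\ne0$ arises $\lesssim1$ times.
\end{proof}

\section{Approximation of $S$}\label{SSec}

Put
$$
S(\alpha)=\sum_{n\le X}\Lambda_C(n)e(\alpha n),\qquad V(\beta)=\int_0^Xe(\beta x)\,dx.
$$
Let $\mf M(R)$ be the set of $\alpha=a/q+\beta\in\R/\Z$ with $(a,q)=1$, $q\le R$ and $|\beta|\le R/(qX)$.

\subsection{$\alpha$ Near a Rational}

\begin{prop}\label{MajorProp}
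If $1\le R\le X$ and $\alpha=a/q+\beta\in\mf M(R)$, then
$$
S(\alpha)-\mf g(a/q)V(\beta)\lesssim X^{1-\eta}R^{1/2}.
$$
No bound on $d(C)$ is needed.
\end{prop}
\begin{proof}
Let $\chi$ be a Dirichlet character modulo $q$. Let $\mc L$ be the $L$-function of the primitive character inducing $\xi\cdot(\chi\circ\Nm)$, and let $r_0\in\{0,1\}$ be the order of its pole. Put $\sigma=1-\eta+\epsilon<1$. All zeros are at distance at least $\epsilon$ from the half-plane $\Re s\ge\sigma$. There, by \cite[Proposition 5.7]{IK},
$$
\frac{\mc L'}{\mc L}(s)+\frac{r_0}{s-1}\ll_\epsilon[L:\Q]\log(q\Delta(|s|+2)).
$$
Recall that $[L:\Q]\ll\log\Delta$. For $1\le x\le X$, Perron's formula gives
$$
\sum_{n\le x}\Lambda_\xi(n)\chi(n)-r_0x+\frac1{2\pi i}\int_{\sigma-iX}^{\sigma+iX}\frac{\mc L'}{\mc L}(s)\frac{x^s}s\,ds\lesssim1.
$$
By partial summation,
$$
\sum_{n\le X}\Lambda_\xi(n)\chi(n)e(\beta n)-r_0V(\beta)\lesssim1+X|\beta|+\int_{-X}^X\Big|\int_1^Xx^{\sigma-1+it}e(\beta x)\,dx\Big|\,dt.
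$$
The second derivative test on dyadic ranges bounds the inner integral by $O(X^\sigma(1+|t|)^{-1/2})$. For $|t|>1+30X|\beta|$ the first derivative test gives $O(X^\sigma/|t|)$. So the right side is $\lesssim X^{1-\eta}(1+X|\beta|)^{1/2}$.

For $(n,q)=1$, the function $e(an/q)$ is a combination of the $\chi(n)$ whose coefficients have total size at most $q^{1/2}$. Together with \eqref{Deuring}, this proves the proposition with $\mf g(a/q)$ replaced by some constant independent of $X$ and $\beta$. To identify the constant, take $\beta=0$, $R=q$ and $X\to\infty$. Since $K\cap\Q(\zeta_{qD})=K^a$, Chebotarev's theorem for $K(\zeta_{qD})$ shows that it is $\mf g(a/q)$.
\end{proof}

\subsection{$\alpha$ Far from Rationals}

\begin{prop}\label{MinorProp}
If $R\le X^{1/2}$ and $\alpha\notin\mf M(R)$, then $S(\alpha)\lesssim XR^{-1/(d(d+1))}$.
\end{prop}
\begin{proof}
We may assume $R\ge1$. Dirichlet's theorem gives $|\alpha-a/q|\le q^{-2}$ with $(a,q)=1$ and $R<q\le X/R$. Apply Lemma \ref{HBLem} with $J=3$ and $F(n)=e(\alpha n)$. Vinogradov's classical estimates \cite[Chapter 13]{IK} bound (II) by $\lesssim X(R^{-1/2}+X^{-1/6})$. When $r=1$, they bound (I) by $\lesssim X/R+X^{1/3}$, after splitting into classes modulo $\mf f$. Both bounds suffice.

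Let $r\ge2$. Apply Lemma \ref{LinesLem} with $A=X^{1/3}$ and $T=\lfloor X^{1/(2r)}\rfloor$. The term $AT^r\le X^{5/6}$ is acceptable. Put $u=r(r+1)/2$ and
$$
f(\beta,\beta')=\sum_{t\le T}e(\beta t^r+\beta'_{r-1}t^{r-1}+\cdots+\beta'_1t).
$$
The mean value theorem of Wooley \cite{Wooley} and Bourgain, Demeter and Guth \cite{BDG} states that $\int_{[0,1]^r}|f|^{2u}\ll T^{u+\epsilon}$. The trigonometric polynomial $f^u$ has $O(T^{u-r})$ frequencies in $\beta'$ and degree $O(T^r)$ in $\beta$. Apply Cauchy--Schwarz in $\beta'$ and the large sieve in $\beta$. For any $T^{-r}$-separated points $\beta_j$ this gives
$$
\sum_j\sup_{\beta'}|f(\beta_j,\beta')|^{2u}\ll T^u\int_{[0,1]^r}|f|^{2u}\lesssim T^{2u}.
$$

Let $M=X/T^r\asymp X^{1/2}$. An arc of length $T^{-r}$ contains $\alpha m$ for
$$
\ll(M/q+1)(q/T^r+1)\ll M/R
$$
of the integers $|m|\le M$. These points therefore split into $O(M/R)$ separated sets, and $\sum_{|m|\le M}W_{r,T,1}(F;m)^{2u}\lesssim M/R$. H\"older's inequality completes the proof.
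\end{proof}

\subsection{Putting it Together}

\begin{cor}\label{RhoCor}
If $\alpha\notin\mf M(R)$, then $S(\alpha)\lesssim X/R+X^{1-\rho}$.
\end{cor}
\begin{proof}
Let $R'$ be least with $\alpha=a/q+\beta\in\mf M(R')$. Then $R<R'\le X^{1/2}$ and $\mf g(a/q)V(\beta)\lesssim X/R'$. If $R'\le X^{2(\eta-\rho)}$, use Proposition \ref{MajorProp}. Otherwise use Proposition \ref{MinorProp} with $R'/2$, noting that $2(\eta-\rho)=d(d+1)\rho$.
\end{proof}

\begin{cor}\label{U2Cor}
For all $\alpha$, we have $\sum_n\Lambda^\flat(n)e(\alpha n)\lesssim XQ^{-1/(d(d+1))}$.
\end{cor}
\begin{proof}
There are at most $DQ^2$ points $x$ in \eqref{SharpDef}, and they have denominators at most $DQ$. Those at distance $\gg(DQ)^{-2}$ from $\alpha$ contribute $\lesssim Q^4$ to $\sum_{n\le X}\Lambda^\sharp(n)e(\alpha n)$, and this covers all but one of them. If $\alpha=a/q+\beta\in\mf M(Q)$, the remaining term is $\mf g(a/q)V(\beta)+O(1)$, and Proposition \ref{MajorProp} applies. If $\alpha\notin\mf M(Q)$, the remaining term, from $x=a/q$ say, is $\lesssim\min(X/q,|q\alpha-a|^{-1})\le X/Q$, and Proposition \ref{MinorProp} applies.
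\end{proof}

\section{Uniformity of $\Lambda^\flat$}\label{GowersSec}

Write $\Z_Y=\Z/Y\Z$, and regard functions on $\Z_Y$ as periodic functions on $\Z$. Most of this section proves the following statement, which involves no primes.

\begin{thm}\label{WeylThm}
Let $s\ge2$ and $d\ge1$. For every bounded $f$ on $\Z_Y$ there is a bounded $F$ on $\Z_Y$ with $|\E f\bar F|\ge\|f\|_{U^{s+1}}^{O(1)}$, such that
$$
\E_{|m|\le M}W_{r,T,\lambda}(F;m)\ll\left(\|f\|_{U^s}+1/T\right)^c
$$
whenever $r\le d$, $T\le Y^{1/(4sd)}$, $M\ge Y/T^r$ and $\lambda$ is bounded. Here $c>0$ and the implied constants depend only on $s$ and $d$.
\end{thm}

\subsection{Gowers Norms and Box Norms}

Let $Z$ be a finite abelian group, let $\langle f,g\rangle=\E f\bar g$, and let $\mc C$ denote complex conjugation. Put $\partial_wf(x)=f(x)\overline{f(x+w)}$. For $v\in Z^s$ put $\partial_v=\partial_{v_1}\cdots\partial_{v_s}$ and
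$$
f_v(x)=\prod_{0\ne\omega\in\{0,1\}^s}\mc C^{|\omega|}f(x+\omega\cdot v),\qquad\Gamma_sf(v)=\E_x\partial_vf(x)=\E_xf(x)f_v(x).
$$
Then $\|f\|_{U^s}^{2^s}=\E_v\Gamma_sf(v)$ and $\|f\|_{U^{s+1}}^{2^{s+1}}=\E_v|\Gamma_sf(v)|^2$. Define
$$
\mc Df(x)=\E_{v\in Z^s}\,\Gamma_sf(v)\overline{f_v(x)}.
$$

Two points $t^0,t^1$ in a product of $n$ finite sets span a \emph{box} with vertices $t^\omega=(t_i^{\omega_i})_i$, for $\omega\in\{0,1\}^n$. The box norm is given by $\|g\|_\square^{2^n}=\E_{t^0,t^1}\prod_\omega\mc C^{|\omega|}g(t^\omega)$. On $Z^s$ we have $\|f(t_1+\cdots+t_s)\|_\square=\|f\|_{U^s}$.

The Gowers--Cauchy--Schwarz inequality \cite[Appendix B]{GT} bounds such an average of $2^n$ different functions by the product of their norms. We also use the \emph{box inequality}: $|\E gb_1\cdots b_n|\le\|g\|_\square$ if each $b_i$ is bounded and independent of $t_i$. In particular, a set of density $\delta$ contains a proportion at least $\delta^{2^n}$ of all boxes.

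\subsection{Chains of Operators}

\begin{defn}
A function of several variables is \emph{$j$-elementary} if it is a product of bounded functions, each depending on at most $j$ variables. Let $\mc P_j^n$ be the set of functions $p$ on $Z$ such that $p(z_1+\cdots+z_n)$ is a convex combination of $j$-elementary functions of $z_1,\ldots,z_n$. An \emph{$(s,n)$-operator} is a map
$$
\mc Kg(x)=\E_w\,p_w(x)g(x+w),\qquad p_w\in\mc P_{s-1}^n.
$$
\end{defn}

These operators and their adjoints preserve boundedness. With $x_j=x_{j-1}+w_j$, we have
\begin{equation}\label{Chain}
\mc K_1\cdots\mc K_ng(x_0)=\E_{w_1,\ldots,w_n}\,g(x_n)\prod_{j=1}^np_{j,w_j}(x_{j-1}).
\end{equation}
Taking a product of probability spaces, we always write the convex combinations for all the $p_{j,w}$ as independent averages over one space. We may then expand them even when the subscript $w_j$ depends on other variables.

Part (b) of the next lemma is a form of a known equivalence between notions of quasirandomness; see \cite{CS}. We need the more precise part (a).

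\begin{lem}\label{ChainLem}
Let $f$ be bounded on $Z$, let $n\ge1$, and put $\delta=\|f\|_{U^{s+1}}$.
\begin{enumerate}
\item[(a)] If $s\ge1$, there are $(s,n)$-operators with $|\langle f,\mc K_1\cdots\mc K_n\mc Df\rangle|\ge\delta^{O(1)}$.
\item[(b)] If $s\ge0$, there is a $p\in\mc P_s^n$ with $\langle f,p\rangle\ge\delta^{O(1)}$.
\end{enumerate}
The exponents depend only on $s$ and $n$.
\end{lem}
\begin{proof}
For $s=0$ take $p=\E f$. Let $s\ge1$, and assume (b) for $s-1$. The operator
$$
\mc K_0g(x)=\E_v\,\overline{f_v(x)}\,\E_yf_v(y)g(y)
$$
is positive semidefinite, preserves boundedness, and sends $f$ to $\mc Df$. By the spectral theorem and Jensen's inequality,
$$
\langle f,\mc K_0^n\mc Df\rangle\ge\langle f,\mc K_0f\rangle^{n+1}=\delta^{O(1)}.
$$
We replace the $n$ copies of $\mc K_0$ one at a time. At each stage the expression has the form $\langle g,\mc K_0g'\rangle$ with $g,g'$ bounded. Put $g^w(x)=g(x)\overline{g'(x+w)}$. Then
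$$
|\langle g,\mc K_0g'\rangle|=|\E_{w,x,v}\,g^w(x)(\partial_wf)_v(x)|\le\E_w\|g^w\|_{U^s}.
$$
Choose $p_w\in\mc P_{s-1}^n$ with $\langle g^w,p_w\rangle\ge\|g^w\|_{U^s}^{O(1)}$. By Jensen's inequality the resulting operator has $\langle g,\mc Kg'\rangle\ge|\langle g,\mc K_0g'\rangle|^{O(1)}$. This proves (a).

For (b), put $x_0=z_1+\cdots+z_n$ in \eqref{Chain} and replace $w_j$ by $w_j-z_j$. Then $x_n$ does not depend on $z$. The factor $p_{j,w_j-z_j}(x_{j-1})$ is an average of products of functions of $z_j$ and at most $s-1$ further $z_i$. Hence $\mc K_1\cdots\mc K_n\mc Df\in\mc P_s^n$, and a unimodular multiple of it proves (b).
\end{proof}

From here to the end of Section \ref{LowerSec}, $Z=\Z_Y$, $0<\delta\le1/2$, and $d\ge1$ is the degree of the polynomials considered. Intervals consist of integers.

\begin{defn}
Fix $M$. For a function $\Psi$ on $\Z_Y^s$ let
$$
[\Psi]_{s,T}=\E_{y\in\Z_Y^s}\big\|\Psi\big(y+(t_1+\cdots+t_{sd})^d(m_1,\ldots,m_s)\big)\big\|_\square^{2^{s+sd}}.
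$$
The box norm is taken in the $s+sd$ variables $m_i\in[-M,M]$ and $t_j\in[-T,T]$.
\end{defn}

\begin{lem}\label{TransferLem}
Let $s\ge2$ and $n\ge\binom{sd+d}d$. Let $F=\mc K_1\cdots\mc K_n\mc Df$, where $f$ is bounded and the $\mc K_j$ are $(s,n)$-operators. If $\E_{|m|\le M}W_{d,T,\lambda}(F;m)\ge\delta$, then $[\Gamma_sf]_{s,T}\ge\delta^{O(1)}$.
\end{lem}
\begin{proof}
Write $m=m_1+\cdots+m_s$ and $t=t_1+\cdots+t_{sd}$. These sums take each value in $[-M,M]$ and $[1,T]$ with probability $\gg1/M$ and $\gg1/T$ respectively. So there are bounded $c_m$ and $\lambda'(t)$, reals $\gamma_m$, and polynomials $P_m=mt^d+\cdots$ with
$$
\big|\E_{m_i,t_j}\,c_m\lambda'(t)e(\gamma_mt)F(P_m(t))\big|\gg\delta.
$$
Write $P_m(t)=mt^d+q_1+\cdots+q_n$. Each $q_j$ is a multiple, depending on $m$ and possibly zero, of a monomial of degree less than $d$ in $t_1,\ldots,t_{sd}$. Put $x_0=P_m(t)$ in \eqref{Chain} and replace $w_j$ by $w_j-q_j$. Then $x_n=mt^d+\sum w_j$.

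Each $x_{j-1}$ is a sum of $n$ terms, each involving at most $d$ of the $t_i$. The subscript $w_j-q_j$ involves at most $d-1$ of them. So $p_{j,w_j-q_j}(x_{j-1})$ is an average of products of bounded factors, each involving at most $(s-1)d+d-1<sd$ of the $t_i$. Also $c_me(\gamma_mt)$ is a product of factors involving one $t_i$ each.

In the definition of $\mc Df(x_n)$ substitute $v_i=y_i-m_it^d$. Every factor of $f_v(x_n)$ is then independent of some $m_i$, and so is $\lambda'(t)$. The only factor that involves all the variables is $\Gamma_sf(v)$. The box inequality gives $\E_y\|\Gamma_sf(v)\|_\square\gg\delta$. Change the signs of the $m_i$ and apply H\"older's inequality.
\end{proof}

\subsection{Lemmas on Alternating Sums}

A \emph{$j$-box} in $I^n$ is a box in $j$ of the coordinates, the others being held fixed. The \emph{alternating sum} of a function $\beta$ on it is $\sum_{\omega\in\{0,1\}^j}(-1)^{|\omega|}\beta(t^\omega)$. Sizes of elements of $\R/\Z$ refer to $\|\cdot\|$.

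\begin{lem}\label{FaceLem}
Let $I$ be finite, let $B\subset I^n$ have density at least $\delta$, and let $\beta:B\to\R/\Z$. Let $x$ range over an interval of at least $M$ integers, and $y$ over a finite probability space. Suppose that there are $j$-elementary functions $b_{x,y}$ on $I^n$ with
$$
\E_y\big|\E_x\,e(x\beta(t))b_{x,y}(t)\big|\ge\delta\qquad\textrm{for all }t\in B.
$$
Then $B$ has a subset of density at least $\delta^{O(1)}$, on every $(j+1)$-box of which the alternating sum of $\beta$ has size at most $\delta^{-O(1)}/M$.
\end{lem}
\begin{proof}
The displayed hypothesis passes to subsets. So it suffices to treat the $O(1)$ sets $J$ of $j+1$ coordinates one after another. For some $y$ and some unimodular $c(t)$,
$$
\E_{x,t}\,1_B(t)c(t)e(x\beta(t))b_{x,y}(t)\ge\delta^2.
$$
Every factor of $b_{x,y}$ omits a coordinate in $J$. Apply the box inequality in these coordinates, then H\"older's inequality, and sum the geometric series in $x$. We find that a proportion $\delta^{O(1)}$ of the boxes in the coordinates $J$ lie in $B$ and have alternating sum of size at most $\delta^{-O(1)}/M$.

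Fix $(t_i^1)_{i\in J}$ so that this holds for all $t^0$ in a set $B'\subset B$ of density $\delta^{O(1)}$. On $B'$ the function $\beta$ is within $\delta^{-O(1)}/M$ of a sum of functions, each omitting a coordinate in $J$. Such functions have alternating sum zero.
\end{proof}

The next lemma cancels the factor $t^d$.

\begin{lem}\label{CancelLem}
Let $h\ge0$ and $n=2h+d$. For $\omega\in\{0,1\}^n$ let $\tau(\omega)=u_0+\sum u_i\omega_i$, with integers $u_i=O(T)$. Let $\Phi:\{0,1\}^n\to\R/\Z$. Suppose that the alternating sums of $\Phi$ on $(h+1)$-boxes are $O(\kappa)$, and that those of $\tau^d\Phi$ on $(h+d)$-boxes are $O(\kappa T^d)$. Let $\sigma$ be the alternating sum of $\Phi$ on $\{0,1\}^h\times\{0\}^{h+d}$. Then
$$
\|c_0u_{h+1}\cdots u_n\sigma\|\ll\kappa T^{h+d},
$$
where $c_0$ is a positive integer depending only on $h$ and $d$.
\end{lem}
\begin{proof}
For $J\subset\{1,\ldots,n\}$ write $\omega^J=\prod_{i\in J}\omega_i$, and similarly $u^J$. Expand $\Phi=\sum_J\sigma_J\omega^J$. The coefficient $\sigma_J$ is, up to sign, an alternating sum on a $|J|$-box. Hence $\sigma_J=O(\kappa)$ for $|J|>h$, and $\sigma=\pm\sigma_{\{1,\ldots,h\}}$.

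The multilinear expansion of $\tau^d$ has degree at most $d$ and integer coefficients $O(T^d)$. For $|J|=d$ its coefficient of $\omega^J$ is $d!\,u^J$. Let $|J'|=h+d$, and consider the coefficient of $\omega^{J'}$ in $\tau^d\Phi$. Sets with $|J|<h$ do not contribute to it, so
$$
d!\sum_{J\subset J',\ |J|=h}u^{J'\setminus J}\sigma_J=O(\kappa T^d).
$$
Multiply by the product of the $h$ numbers $u_i$ with $i\notin J'$. With $J^c$ the complement in $\{1,\ldots,n\}$, we get
$$
\sum_{J\subset J',\ |J|=h}d!\,u^{J^c}\sigma_J=O(\kappa T^{h+d}).
$$
The inclusion matrix of $h$-subsets against $(h+d)$-subsets of a $(2h+d)$-set is square, and it is non-singular by Gottlieb's theorem \cite{Gottlieb}. Multiplying by its adjugate proves the lemma.
\end{proof}

We also need a simple case of a lemma of Vinogradov.

\begin{lem}\label{RatLem}
Let $2\kappa T^j<1$. Suppose that $\|u_1\cdots u_j\beta\|\le\kappa$ for at least $\delta T^j$ tuples of integers $0<|u_i|\le T$. Then $\beta$ is within $O(\delta^{-j}\kappa T^{-j})$ of a fraction with denominator $O(\delta^{-2})$.
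\end{lem}
\begin{proof}
For each tuple, $\beta$ is within $\kappa/u$ of a fraction with denominator $u=|u_1\cdots u_j|$. Two such fractions differ by less than $1/(uu')$, so they all equal one reduced fraction $a/q$. At most $\tau_j(q)(2T)^j/q\ll T^jq^{-1/2}$ tuples have $q|u$, where $\tau_j$ is the $j$-fold divisor function. Hence $q\ll\delta^{-2}$. Finally, one of the given tuples has $|u_i|\gg\delta T$ for all $i$.
\end{proof}

\subsection{Lowering the Degree}\label{LowerSec}

For $\beta\in Y^{-1}\Z/\Z$ put $\hat g(\beta)=\E_xg(x)e(\beta x)$. For $v\in\Z_Y^{s-1}$ and $x\in\Z_Y$ we have
\begin{equation}\label{Positive}
\Gamma_sg(v,x)=\Gamma_{s-1}(\partial_xg)(v)=\sum_\beta a_v(\beta)^2e(\beta x),\qquad a_v=|\widehat{\partial_vg}|.
\end{equation}

\begin{prop}\label{LowerProp}
Let $s\ge1$, $M\ge Y/T^d$ and $\delta^{-A}\le T\le Y^{1/(4sd)}$, with $A$ large in terms of $s$ and $d$. Let $g$ be bounded, with $[\Gamma_sg]_{s,T}\ge\delta$.
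\begin{enumerate}
\item[(a)] If $s=1$, then $|\hat g(\beta)|\ge\delta^{O(1)}$ for some $\beta$ in a set $\Xi$ of size at most $\delta^{-O(1)}$ that does not depend on $g$.
\item[(b)] If $s\ge2$, then $\E_x[\Gamma_{s-1}(\partial_xg)]_{s-1,T'}\ge\delta^{O(1)}$, where $T'/T$ is a positive integer depending only on $s$ and $d$.
\end{enumerate}
\end{prop}
\begin{proof}
Put $h=(s-1)d$ and $n=2h+d$. Below, ``many'' means a proportion at least $\delta^{O(1)}$, and ``large'' means at least $\delta^{O(1)}$ in absolute value. These exponents do not depend on $A$.

\emph{Step 1: a frequency function.} Expand $[\Gamma_sg]_{s,T}$ as an average over boxes. The argument at the first vertex is uniformly distributed, since $y$ is. Averaging the remaining factors gives a bounded $\Psi^*$ with $\langle\Gamma_sg,\Psi^*\rangle\ge\delta$. By Gowers--Cauchy--Schwarz,
\begin{equation}\label{Dual}
|\langle\Psi,\Psi^*\rangle|^{2^{s+sd}}\le[\Psi]_{s,T}\qquad\textrm{for every }\Psi.
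\end{equation}
Let $a_v^*(\beta)=|\E_xe(\beta x)\overline{\Psi^*(v,x)}|$. By \eqref{Positive}, $\E_v\sum_\beta a_v^2a_v^*\ge\delta$. By H\"older and Parseval, $\sum_\beta a_v^{3/2}(a_v^*)^{1/2}\le1$. So for many $v$ there is a frequency $\varphi(v)$ at which both $a_v$ and $a_v^*$ are at least $\delta^2/4$.

\emph{Step 2: polynomial structure for $\varphi$.} Choose a bounded $c(v)$, supported on these $v$, so that
$$
\mc I=\E_{v,x}\,c(v)e(\varphi(v)x)\prod_{\omega\in\{0,1\}^{s-1}}\mc C^{|\omega|}g_\omega(x+\omega\cdot v)
$$
is large when every $g_\omega=g$. For any bounded $g_\omega$,
$$
|\mc I|^4\le\E_v\Big\|\prod_\omega\mc C^{|\omega|}g_\omega(\cdot+\omega\cdot v)\Big\|_{U^2}^4\le\prod_\omega\|g_\omega\|_{U^{s+1}}^4.
$$
As a function of one $g_\omega$, we have $|\mc I|=|\langle g_\omega,g^*\rangle|$ with $g^*$ bounded. Putting $g^*$ in that place gives the value $\E|g^*|^2\ge|\mc I|^2$. Hence $\|g^*\|_{U^{s+1}}$ is large. By Lemma \ref{ChainLem}(b), $\mc I$ stays large when $g_\omega$ is replaced by some $p_\omega\in\mc P_s^{n'}$, where $n'=\binom{n+d}d+1$. Do this for each $\omega$ in turn. We obtain a set $\mc A$ of many $v$, all as in Step 1, on which
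\begin{equation}\label{PhiPoly}
\Big|\E_x\,e(\varphi(v)x)\prod_\omega\mc C^{|\omega|}p_\omega(x+\omega\cdot v)\Big|\ge\delta^{O(1)}.
\end{equation}
Let $\Psi(v,x)=1_{\mc A}(v)c'(v)e(\varphi(v)x)$. For suitable unimodular $c'(v)$ the product $\langle\Psi,\Psi^*\rangle$ is large. By \eqref{Dual}, so is $[\Psi]_{s,T}$.

\emph{Step 3: passing to $n$ variables.} Write $z=(y_i,m_i^0,m_i^1)_{i<s}$. For an integer $\tau$ and $\omega\in\{0,1\}^{s-1}$, let $v_\omega(\tau)=(y_i+m_i^{\omega_i}\tau^d)_{i<s}$. Call $\tau$ \emph{admissible} if every $v_\omega(\tau)$ lies in $\mc A$. In that case put
$$
\Phi(\tau)=\sum_\omega(-1)^{|\omega|}\varphi(v_\omega(\tau)),\qquad\theta_{z,m,m'}(\tau)=e\big((m-m')\tau^d\Phi(\tau)\big).
$$
Put $\theta_{z,m,m'}(\tau)=0$ otherwise. Then
$$
[\Psi]_{s,T}=\E_z\E_{|m|,|m'|\le M}\|\theta_{z,m,m'}(t_1+\cdots+t_{sd})\|_\square^{2^{sd}}.
$$
Identify $I=[-sdT,sdT]$ with $\Z/|I|\Z$. We claim that
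$$
\|\theta(t_1+\cdots+t_{sd})\|_\square^{2^{sd}}\ll\|\theta\|_{U^{sd}(I)}.
$$
This is clear if $sd=1$. Otherwise fix the corner $t^1$ and apply the box inequality on $I^{sd}$, treating the indicators of $|t_i|\le T$ as further factors.

Apply Lemma \ref{ChainLem}(b) to each $\theta_{z,m,m'}$ on $I$, with $n$ summands. The representative in $I$ of $t_1+\cdots+t_n$ is $\tau=\tau_*+t_1+\cdots+t_n$, where $\tau_*$ is one of $O(1)$ multiples of $|I|$. Fix a suitable $m'$ and $\tau_*$. For many $z$ we obtain a set $B$ of many $t\in I^n$ on which $\tau$ is admissible and
\begin{equation}\label{TauPoly}
\big|\E_{|m|\le M}\,e(m\tau^d\Phi(\tau))b_m(t)\big|\ge\delta^{O(1)},
\end{equation}
where the $b_m$ are $(h+d-1)$-elementary.

\emph{Step 4: two families of small alternating sums.} Fix such a $z$. Apply Lemma \ref{FaceLem} to \eqref{TauPoly}, and recall that $1/M\le T^d/Y$. After shrinking $B$, the alternating sums of $\tau^d\Phi(\tau)$ on its $(h+d)$-boxes are $O(\kappa T^d)$, where $\kappa=\delta^{-O(1)}/Y$.

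Next insert $v=v_{\omega'}(\tau)$ in \eqref{PhiPoly}. The argument of each $p_\omega$ is $x$ plus $n'-1$ terms, each involving at most $d$ of the $t_i$. Expand $p_\omega$ into $s$-elementary functions. Factors not involving $x$ come out of the average over $x$. The others involve at most $(s-1)d=h$ of the $t_i$. So Lemma \ref{FaceLem} applies to $\varphi(v_{\omega'}(\tau))$, with $j=h$ and an interval of length $Y$. Apply it for each $\omega'$. After shrinking $B$ again, the alternating sums of $\Phi(\tau)$ on its $(h+1)$-boxes are $O(\kappa)$.

\emph{Step 5: cancelling $\tau^d$.} Many pairs $t^0,t^1\in I^n$ span a box contained in $B$. As $T\ge\delta^{-A}$, this remains true if we require all $u_i=t_i^1-t_i^0$ to be non-zero. On each such box Lemma \ref{CancelLem} gives
$$
\|c_0u_{h+1}\cdots u_n\sigma\|\ll\kappa T^{sd}.
$$
Here $\sigma$ depends only on $z$, $t^0$ and $t_1^1,\ldots,t_h^1$. For many values of these data, the inequality holds for many tuples $(u_{h+1},\ldots,u_n)$. Our bounds on $T$ make $\kappa T^{2sd}$ small, so Lemma \ref{RatLem} applies with $j=sd$. Thus $\sigma$ is within $\delta^{-O(1)}/Y$ of a fraction with denominator at most $\delta^{-O(1)}$. The elements of $Y^{-1}\Z/\Z$ with this property form a set $\Xi$ of size at most $\delta^{-O(1)}$.

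If $s=1$, then $\sigma$ is the single value of $\varphi$, and (a) follows.

Let $s\ge2$. Fix a popular value $\beta_0\in\Xi$ of $\sigma$. By averaging, fix $t_{h+1}^0,\ldots,t_n^0$ as well, and absorb their sum and $\tau_*$ into the variable $t_1$. Now $t_1,\ldots,t_h$ lie in $[-T',T']$ with $T'=O(T)$. We have shown that, for many of the boxes in the definition of $[\,\cdot\,]_{s-1,T'}$, all the arguments $v$ lie in $\mc A$ and the alternating sum of the $\varphi(v)$ equals $\beta_0$. By \eqref{Positive},
$$
\E_x\,e(-\beta_0x)[\Gamma_{s-1}(\partial_xg)]_{s-1,T'}
$$
is the average over boxes of $\sum\prod a_v(\beta_v)^2$. The product is over the vertices, and the sum is over assignments of frequencies to the vertices with alternating sum $\beta_0$. All terms are non-negative. The assignment $\beta_v=\varphi(v)$ shows that the total is large, which proves (b).
\end{proof}

\subsection{Putting it Together}

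\begin{proof}[Proof of Theorem \ref{WeylThm}]
Take $F=\mc K_1\cdots\mc K_n\mc Df$ from Lemma \ref{ChainLem}(a), with $n=\binom{sd+d}d$. Suppose that $\E_mW_{r,T,\lambda}(F;m)=2\delta$. We may assume that $T\ge\delta^{-A}$ for a large constant $A$, and must show that $\|f\|_{U^s}\ge\delta^{O(1)}$.

We use the preceding results with $r$ in place of $d$. Lemma \ref{TransferLem} gives $[\Gamma_sf]_{s,T}\ge\delta^{O(1)}$. Apply Proposition \ref{LowerProp}(b) $s-1$ times, each time passing to the $x$ for which the new quantity is at least $\delta^{O(1)}$. The hypotheses persist, since $T$ is large and grows only by bounded factors while $s$ decreases. Then apply (a), and choose a popular $\beta\in\Xi$. We get
$$
\delta^{O(1)}\le\E_{v\in\Z_Y^{s-1}}|\widehat{\partial_vf}(\beta)|^2=\E_x\,e(-\beta x)\|\partial_xf\|_{U^{s-1}}^{2^{s-1}}\le\|f\|_{U^s}^{2^s}.
$$
\end{proof}

\begin{thm}\label{UniformThm}
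Let $3X\le Y\ll X$, and regard $\Lambda^\flat$ as a function on $\Z_Y$. For every $s\ge2$ there is a $c=c(s,k,d)>0$ with $\|\Lambda^\flat\|_{U^s}\lesssim X^{-c}$.
\end{thm}
\begin{proof}
Corollary \ref{U2Cor} and Parseval's identity give the case $s=2$. Assume the result for $s$. Divide $\Lambda^\flat$ by a number $\lesssim1$, at least $1$, to get a bounded function $f$. Take $F$ from Theorem \ref{WeylThm}; its bound also holds for $\bar F$.

Apply Lemma \ref{HBLem} to $\sum\Lambda_C\bar F$ with $J=10sd$. By \eqref{SharpTypeI}, the sum $\sum\Lambda^\sharp\bar F$ also reduces to sums (I), with $L=\Q$, on expanding $\nu$ in characters modulo $D$. For (I), use Lemma \ref{LinesLem} with $T=\lfloor U^{1/r}\rfloor$. For (II), complete the sum over $t$ and take $r=1$ and $P(t)=mt$. In both cases the sum is
$$
\lesssim X/U+X\,\E_{|m|\le M}W_{r,T,\lambda}(\bar F;m),
$$
where $U^{1/d}\ll T\le Y^{1/(4sd)}$ and $Y/T^r\le M\ll Y/T^r$. Theorem \ref{WeylThm} now gives
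$$
\|f\|_{U^{s+1}}^{O(1)}\le|\langle f,F\rangle|\lesssim\big(\|f\|_{U^s}+U^{-1/d}\big)^{c'}
$$
for some $c'>0$. This proves the result for $s+1$.
\end{proof}

\section{Proof of Theorem \ref{MainThm}}\label{MainSec}

Restore the index $i$. The left side of \eqref{EDef} is $\int_0^1\prod_iS_i(a_i\alpha)e(-N\alpha)\,d\alpha$. Put $R=X^\eta/2$, so that the arcs of $\mf M=\mf M(R)$ are disjoint. We may assume that $|N|\le k\Delta X$, since otherwise $E(N)=0$.

\subsection{The Error Terms}

If $\alpha\notin\mf M$, then $a_i\alpha\notin\mf M(R/\Delta)$. So Corollary \ref{RhoCor} gives $S_i(a_i\alpha)\lesssim X^{1-\rho}$ whenever $d(C_i)\le d$. Also $\int_0^1|S_i(a_i\alpha)|^2d\alpha\lesssim X$ for every $i$. For $k\ge3$ the complement of $\mf M$ therefore contributes $\lesssim X^{k-1-(k-2)\rho}$. For $k=2$, Bessel's inequality bounds the sum over $N$ of the squares of its contributions by $\lesssim X^{3-2\rho}$.

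On $\mf M$ we replace the $S_i(a_i\alpha)$, one at a time, by $\mf g_i(a_ia/q)V(a_i\beta)$. The square of each of these functions also has integral $\lesssim X$. Split $\mf M$ dyadically according to the size $R'\le R$ of $\max(q,qX|\beta|)$. By Proposition \ref{MajorProp}, each difference is $\lesssim X^{1-\eta}R'^{1/2}$, and every other factor is
$$
\lesssim X/R'+X^{1-\eta}R'^{1/2}\lesssim XR'^{-1/2}.
$$
Estimate two of the other factors in $L^2$. The replacement then costs $\lesssim X^{k-1-\eta}$ if $k\ge4$, and $\lesssim X^{2-\eta/2}$ if $k=3$. If $k=2$, Bessel's inequality bounds the sum over $N$ of its squares by $\lesssim X^{3-\eta}$. Since $\rho\le\eta/2$, these errors are acceptable.

\subsection{The Main Term}

We are left with
$$
\sum_{q\le R}\mf s(q)\int_{|\beta|\le R/(qX)}\prod_iV(a_i\beta)e(-N\beta)\,d\beta,
$$
where
$$
\mf s(q)=\sum_{a\in(\Z/q\Z)^*}e(-aN/q)\prod_i\mf g_i(a_ia/q).
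$$
No prime divides all the $a_i$. So by \eqref{gFormula}, $\mf s(q)=0$ unless $q$ divides $P_z=D\prod_{p\le z,\,p\nmid D}p$ for some $z$. Write such a $q$ as $q_1q_2$, where $q_2$ is its largest divisor prime to $Da_1\cdots a_k$. Then $q_1\le\Delta^{O(1)}$, and
$$
\mf s(q)=\mf s(q_1)\left(\frac{\mu(q_2)}{\phi(q_2)}\right)^kc_{q_2}(N)\ll\Delta^{O(1)}(q,N)q^{\epsilon-k}.
$$
The integral over all $\beta\in\R$ is $C_\infty\ll X^{k-1}$, and its tail is $O((qX/R)^{k-1})$. Completing the integral and the sum therefore costs $\lesssim X^{k-1}/R$, provided that $k\ge3$ or $N\ne0$. This is acceptable in both parts of the theorem.

Finally, orthogonality and the Chinese Remainder Theorem give
$$
\sum_{q|P_z}\mf s(q)=\left(\prod_i\frac{|C_i|}{|G_i|}\right)C_D\prod_{p\le z,\ p\nmid D}C_p.
$$
Letting $z\to\infty$ proves Theorem \ref{MainThm}.

\subsection{Optimality}

\begin{prop}\label{OptimalProp}
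Let $0<\eta'\le1$. Suppose that for every Galois $K/\Q$ there is a $k\ge3$ such that, with $K_i=K$, $C_i=\{1\}$ and $a_i=1$, we have $E(N)\ll_KX^{k-1-\eta'}$ for all $N$ and $X$. Then $\eta'\le\eta$.
\end{prop}
\begin{proof}
Sum \eqref{EDef} over $N$, writing its main term as $C_\infty\sum_q\mf s(q)$. As a function of $N$, $C_\infty$ has integral $X^k$ and total variation $O(X^{k-1})$. So $q=1$ contributes $(X/|G|)^k+O(X^{k-1})$. By partial summation, a fraction $a/q\ne0$ contributes $O_K(X^{k-1}q^{\epsilon-k}\|a/q\|^{-1})$, and these bounds sum to $O_K(X^{k-1})$. Hence
$$
S(0)^k=(X/|G|)^k+O_K(X^{k-\eta'}),
$$
and so $|G|S(0)=X+O_K(X^{1-\eta'})$.

For $K=\Q$, Littlewood's oscillation theorem now forces $\eta'\le1/2$. In general, $|G|S(0)$ differs by $O_K(X^{1/2})$ from the summatory function of the coefficients of $-\zeta_K'/\zeta_K$. Thus $\zeta_K$ has no zero in $\Re s>1-\eta'$. By the Aramata--Brauer theorem the same holds for every subfield of $K$.
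\end{proof}

\section{Proof of Theorem \ref{SystemThm}}\label{SystemSec}

\subsection{Dealing with $\Lambda^\flat$}

We may assume that $d\ge2$. Choose a prime $Y\in[3X,6X]$. We use a quantitative form of the generalized von Neumann argument of \cite{GT}. Let $f_1,\ldots,f_k$ be bounded and supported on $[1,X]$, and fix $i$. Write $\dot\psi_j$ for the linear part of $\psi_j$.

There are $k+1$ integer vectors $u_0,\ldots,u_k$ of size $\Delta^{O(1)}$, and an integer $0<b\le\Delta^{O(1)}$, such that $\dot\psi_i(u_j)=b$ for all $j$, while $\dot\psi_j(u_j)=0$ for $j\ne0,i$. Let $\varrho$ be a small negative power of $X$. Translating $x$ by $\sum h_ju_j$, with $1\le h_j\le\varrho X$, changes $\sum_{x\in\Omega}\prod f_j(\psi_j(x))$ by $\lesssim\varrho X^n$, since $\Omega$ is convex.

Fix $x$ and average over the $h_j$. For $j\ne i$ the factor $f_j$ omits $h_j$. The argument of $f_i$ is $\psi_i(x)+b\sum h_j\in[1,2X]$, and $b$ is invertible modulo $Y$. The box inequality on $\Z_Y^{k+1}$ gives
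$$
\sum_{x\in\Omega\cap\Z^n}\prod_jf_j(\psi_j(x))\lesssim X^n\big(\varrho+\varrho^{-k-1}\|f_i\|_{U^{k+1}}\big).
$$
The functions $\Lambda_{C_j}$ and $\Lambda_j^\sharp$ are $\lesssim1$ on $[1,X]$. So Theorem \ref{UniformThm} allows us to replace each $\Lambda_{C_i}$ by $\Lambda_i^\sharp$, with an error $\lesssim X^{n-c}$ for some $c=c(k,d)>0$.

\subsection{Dealing with $\Lambda^\sharp$}

Let $\Lambda_p(m)=\frac p{p-1}1_{p\nmid m}$. For squarefree $q$ we have $\mu(q)c_q/\phi(q)=\prod_{p|q}(\Lambda_p-1)$. Expand $\prod_i\Lambda_i^\sharp(\psi_i(x))$ into terms indexed by squarefree $q_1,\ldots,q_k\le Q$ prime to $D$. Each term is at most $D^k$ in size and has period at most $DQ^k$. Replacing its sum over $\Omega$ by $\mathrm{vol}(\Omega)$ times its mean therefore costs $\lesssim X^{n-1}Q^{2k}\le X^{n-1/2}$ in total. The mean is
$$
\left(\prod_i\frac{|C_i|}{|G_i|}\right)C_D\prod_{p\nmid D}b_p(\{i:p|q_i\}),\qquad b_p(J)=\E_{x\bmod p}\prod_{i\in J}\big(\Lambda_p(\psi_i(x))-1\big).
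$$

We always have $|b_p(J)|\le1$. Outside a set of primes with product at most $\Delta^{O(1)}$, the $\dot\psi_i$ are non-zero and pairwise independent modulo $p$. For these primes $b_p(J)=0$ if $|J|=1$. If $|J|\ge2$, expanding $\Lambda_p(m)-1=(1-p1_{p|m})/(p-1)$ gives $b_p(J)\ll p^{-2}$. Removing the conditions $q_i\le Q$ thus changes the sum of the means by
$$
\ll\Delta^{O(1)}\sum_{q>Q}q^{\epsilon-2}\lesssim1/Q.
$$
The completed sum factors over primes, and $\sum_Jb_p(J)=C_p$. This proves Theorem \ref{SystemThm}.

\section{Application}\label{AppSec}

The polynomial dependence on $\Delta$ gives analogues of Linnik's theorem.

\begin{thm}
For all $k\ge3$ and $d$ there is an $A$ with the following property. Consider Galois fields of absolute discriminant at most $\Delta\ge2$, and classes with $d(C)\le d$.
\begin{enumerate}
\item[(a)] Every such class contains a non-constant $k$-term arithmetic progression of primes less than $\Delta^A$.
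\item[(b)] Given three such classes, every odd $N\ge\Delta^A$ lying in $H_1+H_2+H_3$ modulo $D$ is a sum of three primes, one from each class.
\end{enumerate}
\end{thm}
\begin{proof}
For (a), apply Theorem \ref{SystemThm} to $\psi_i(x,y)=x+(i-1)y$ on the region $x,y\ge1$, $\psi_k\le X$. The points with $y\equiv0$ show that no local factor vanishes. For (b), apply Theorem \ref{MainThm} with $X=N$ and $a_1=a_2=a_3=1$. The hypotheses on $N$ again ensure that no local factor vanishes.

In both cases $C_D\ge D^{-O(1)}$, $\prod_{p\nmid D}C_p\gg1$, and each density $|C|/|G|$ is $\gg1/\Delta$. So the main term is $\gg\Delta^{-O(1)}X^2$. The error is $O(\Delta^{O(1)}X^{2-c})$ for some $c>0$, and is smaller once $X$ exceeds a suitable power of $\Delta$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BDG} J. Bourgain, C. Demeter and L. Guth, \emph{Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three}, Ann. of Math. 184 (2016).

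\bibitem{BM} T. D. Browning and L. Matthiesen, \emph{Norm forms for arbitrary number fields as products of linear polynomials}, arXiv:1307.7641.

\bibitem{CS} D. Castro-Silva, \emph{Quasirandomness in additive groups and hypergraphs}, preprint (2021).

\bibitem{CT} Cureton and Thorner, preprint (2026), Theorem 1.1 and Corollary 1.2, as quoted in the introduction of \cite{Liu}.

\bibitem{FKS} C. Frei, P. Koymans and E. Sofos, \emph{Vinogradov's three primes theorem with primes having given primitive roots}, arXiv:1804.00573.

\bibitem{FT} C. Frei and M. Tinkov\'a, \emph{Linear constellations in primes with arithmetic restrictions}, with an appendix joint with J. K\"onig, arXiv:2408.17441.

\bibitem{Gottlieb} D. H. Gottlieb, \emph{A certain class of incidence matrices}, Proc. Amer. Math. Soc. 17 (1966).

\bibitem{GT} B. Green and T. Tao, \emph{Linear equations in primes}, Ann. of Math. 171 (2010).

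\bibitem{GTZ} B. Green, T. Tao and T. Ziegler, \emph{An inverse theorem for the Gowers $U^{s+1}[N]$-norm}, Ann. of Math. 176 (2012).

\bibitem{HB1} D. R. Heath-Brown, \emph{Prime numbers in short intervals and a generalized Vaughan identity}, Canad. J. Math. 34 (1982).

\bibitem{HB2} D. R. Heath-Brown, \emph{The ternary Goldbach problem}, Rev. Mat. Iberoamericana 1 (1985).

\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory}, American Mathematical Society, 2004.

\bibitem{Kane} D. M. Kane, \emph{An asymptotic for the number of solutions to linear equations in prime numbers from specified Chebotarev classes}, Int. J. Number Theory 9 (2013); arXiv:1009.1368.

\bibitem{Leng} J. Leng, \emph{Efficient equidistribution of nilsequences}, arXiv:2312.10772.

\bibitem{LSS} J. Leng, A. Sah and M. Sawhney, \emph{Quasipolynomial bounds on the inverse theorem for the Gowers $U^{s+1}[N]$-norm}, arXiv:2402.17995.

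\bibitem{Liu} B. Liu, \emph{Zero-free half-planes for Hecke $L$-functions over number fields and Quasi-Riemann Hypothesis}, arXiv:2610.26835.

\bibitem{Manners} F. Manners, \emph{True complexity and iterated Cauchy--Schwarz}, preprint (2021).

\bibitem{MV} H. L. Montgomery and R. C. Vaughan, \emph{The exceptional set in Goldbach's problem}, Acta Arith. 27 (1975).

\bibitem{QRH} OpenAI, \emph{The Quasi-Riemann Hypothesis: A Zero-Free Half-Plane $\Re s>7/8$}, preprint (2026), github.com/openai/math.

\bibitem{Peluse} S. Peluse, \emph{On the polynomial Szemer\'edi theorem in finite fields}, Duke Math. J. 168 (2019).

\bibitem{PA} J. Pintz and I. Alth\"ofer, \emph{The Goldbach exceptional set: an exponent $7/12$ and conditional refinement}, arXiv:2610.15559.

\bibitem{Wooley} T. D. Wooley, \emph{The cubic case of the main conjecture in Vinogradov's mean value theorem}, Adv. Math. 294 (2016).

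\end{thebibliography}

\end{document}
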